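# Approximating matrix polynomials with a cube-root number of matrix-matrix multiplications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the number of matrix-matrix multiplications needed to compute $p(X)$ to a prescribed accuracy when $X$ is Hermitian and linear combinations are free. For a general polynomial of degree $d$, the Paterson–Stockmeyer method and its refinements use on the order of $\sqrt d$ multiplications, which is optimal for exact evaluation. We show that it is not optimal for approximate evaluation. For polynomials bounded by one on $[-1,1]$ and error $2^{-b}$, the worst-case number of multiplications is of order $\min\{d^{1/2},(db)^{1/3}\}$, uniformly in $d$ and $b$. The scheme is explicit and trades working precision for multiplications. We determine this trade-off as well: with $P$-bit arithmetic the optimal order is $(db/P)^{1/2}$, until the cube root is reached. As a consequence we obtain the optimal fixed-cost approximation rates for the classical smoothness classes. In particular, Jackson's inequality holds for $m$ multiplications with $m^3$ in place of the degree. For general non-Hermitian matrices, we prove that the exponent $1/2$ cannot be lowered.

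## 1. Introduction

This paper concerns the computation of a matrix function $f(X)$, where $X\in\mathbb C^{n\times n}$ is large and dense [11]. Many methods for this task are built from two kinds of operations:

- linear combinations of available matrices, which are cheap and are not counted;
- products of two available matrices, each of which has unit cost.

Following Jarlebring and Lorentzon [14], we write $\Pi^*_{2^m}$ for the set of polynomials that can be evaluated with at most $m$ products. The best accuracy attainable with this budget, over all Hermitian $X$ with $\|X\|\le1$, is

$$
E_m^*(f):=\inf_{q\in\Pi^*_{2^m}}\|f-q\|. \tag{1.1}
$$

Here $\|\cdot\|$ denotes the spectral norm of a matrix and the maximum norm on $[-1,1]$ of a function. In [14], minimization over $\Pi^*_{2^m}$ is called the *fixed cost approximation problem*, and it is the stated motivation for studying this set. Our objective is to determine the worst-case order of (1.1) for polynomials, for functions of finite smoothness, and for analytic functions.

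The standard approach is to approximate $f$ by a polynomial of degree $d$ and to evaluate that polynomial exactly. Paterson and Stockmeyer [17] showed that $O(\sqrt d)$ products suffice, and that this order is necessary for a generic polynomial. Their method is analyzed in [8]. Cheaper schemes were found by Sastre [19], and recent work provides stable schemes that save one or two products [3, 12]. Numerical optimization over $\Pi^*_{2^m}$ is developed in [13]. Jarlebring and Lorentzon proved that $\dim\Pi^*_{2^m}=m^2$ for $m>2$. This suggests that $m$ products are worth about $m^2$ degrees; see also [4, Section 6.3]. Much faster convergence is known for particular functions, such as the exponential [1], roots [9] and the step function [18], but it relies on their functional equations. To our knowledge, the order $\sqrt d$ has not been improved for general polynomials, at any accuracy.

Let $M(d,b)$ be the least $m$ such that $E_m^*(p)\le2^{-b}$ for every real polynomial $p$ of degree at most $d$ with $\|p\|\le1$. Our main result, Theorem 4.3, is

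$$
M(d,b)\asymp\min\{d^{1/2},\,(db)^{1/3}\},\qquad d\ge2,\quad b\ge1. \tag{1.2}
$$

The symbol $\asymp$ means that the ratio of the two sides lies between two positive constants, which here are absolute. Thus the cost at any fixed accuracy is of order $d^{1/3}$. The Paterson–Stockmeyer order is optimal only when at least a constant multiple of $\sqrt d$ correct bits is required.

The gain comes from storing several coefficients in the digits of one scalar, so it requires extra working precision. Theorem 4.4 quantifies this. With $P$-bit arithmetic, and with rounding errors taken into account, the optimal number of products is

$$
\asymp (db/P)^{1/2}\qquad\text{for } C_0(b+\log d)\le P\le (db)^{1/3}. \tag{1.3}
$$

In Section 5 we deduce that every continuous function satisfies

$$
E_m^*(f)\le C_r\,\omega_r(f,m^{-3}),\qquad m\ge r, \tag{1.4}
$$

where $\omega_r$ is the modulus of smoothness of order $r$, and that the exponent $3$ is optimal. For a Lipschitz function, the error $O(m^{-2})$ of the standard approach becomes $O(m^{-3})$. In the same section we treat analytic functions, and we show that the restriction to a real spectrum is essential.

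Several ingredients come from other fields. Reading the digits of a parameter by a deep computation is the *bit extraction* technique of neural network theory [5, 15]. Yarotsky [24] applied it to approximation; see [25] for polynomial activations and [16, 21] for further developments. For univariate functions of smoothness $\alpha$, these works give the exponent $2\alpha$ in terms of network size, which matches the exponent of the standard approach above. We reach $3\alpha$ by running a Paterson–Stockmeyer-type evaluation on packed coefficients and extracting digits only once, at the end. The main new tool is Theorem 3.2. It produces integer approximations of $J$ powers, with $O(J)$ bits each, at the cost of rounding a single $J$-bit number. This is what makes (1.2) sharp for all $b$. The lower bounds are applications of Warren's theorem [23] in the manner of [10].

The computational model is described in Section 2. Section 3 shows how to carry out integer arithmetic with polynomials, and Section 4 proves (1.2) and (1.3). All logarithms are to base two.

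## 2. Evaluation scheme

### 2.1. Definition of the evaluation scheme

As in [14], an element $q\in\Pi^*_{2^m}$ is given by a triplet $(A,B,c)$ with $m^2+4m+2$ entries. We set $Q_1=I$, $Q_2=X$ and

$$
Q_{k+2}=\Big(\sum_{j=1}^{k+1}a_{kj}Q_j\Big)\Big(\sum_{j=1}^{k+1}b_{kj}Q_j\Big)\quad(1\le k\le m),\qquad q(X)=\sum_{j=1}^{m+2}c_jQ_j. \tag{2.1}
$$

Our constructions use real entries. The lower bounds hold for complex entries too.

More generally, a *scheme* is a sequence of real linear combinations and products, applied to some inputs and the constant $1$. Its *cost* is the number of products. A scheme with one input and one output takes the form (2.1) once consecutive linear combinations are merged. Complex quantities are represented by their real and imaginary parts, which changes the cost by a constant factor.

### Example of a packed evaluation

The polynomials $3+2t+t^2$ and $5+t+4t^2$ can be stored together as

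$$
3005+2001\,t+1004\,t^2 .
$$

At $t=7$ this equals $66208$, and the two values $66$ and $208$ can be read from the digits. One evaluation has done the work of two.

Two obstacles stand in the way of using this within (2.1). The digits must be read by a polynomial. Moreover, the powers of $t$ must be replaced by short integers, since the blocks of digits otherwise overlap. Both obstacles are removed in Section 3.

### 2.2. Propagation of errors

Consider a scheme whose inputs range over a bounded real set $S$. We arrange its operations in layers, so that each operation uses only inputs and results of earlier layers. For each layer, let $\Gamma\ge2$ be a bound for

- the absolute value on $S$ of every operand used in the layer, and
- the sum of the absolute values of the coefficients of each linear combination in the layer.

The sum of $\log\Gamma$ over all layers is called the *load* of the scheme on $S$. Costs and loads add when schemes are executed one after another.

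**Lemma 2.1.** *Let a scheme have load $\lambda$ on $S$. Apply it to a point of $S$, or, if it has one input, to a Hermitian matrix with eigenvalues in $S$. Suppose that the inputs and the results of all operations are perturbed by arbitrary terms of norm at most $\delta\le2^{-3\lambda}$. Then every computed quantity differs from its exact value by at most $2^{3\lambda}\delta$.*

*Proof.* Suppose that all errors before a given layer are at most $e$, where $\delta\le e\le1$. The exact operands of the layer have norm at most $\Gamma$. Hence the error of a linear combination is at most $\Gamma e+\delta$, and the error of a product is at most $2\Gamma e+e^2+\delta$. Both are at most $\Gamma^3e$. The claim follows by induction over the layers. ∎

The perturbations in Lemma 2.1 need not commute with $X$.

## 3. Integer arithmetic by polynomials

### 3.1. Elementary operations

A polynomial cannot round all real numbers correctly, because it is continuous. The next lemma therefore gives two kinds of guarantees: boundedness for all inputs in range, and high accuracy for inputs away from the jumps.

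**Lemma 3.1.** *Let $k,T\ge2$ and $1\le q\le2^k$ be integers. There are schemes with the following outputs. The input range is $[-1,1]$ in (b) and (f), and $[-2^k,2^k]$ otherwise.*

*(a) Exponential: $\zeta(y)$ with $|\zeta(y)|\le1$ and $|\zeta(y)-e^{i\pi y}|\le2^{-T}$.*

*(b) Sign: $\sigma(y)\in[-1,1]$ with $y\sigma(y)\ge0$. If $|y|\ge2^{-k}$, then $|\sigma(y)-\operatorname{sign}y|\le2^{-T}$.*

*(c) Rounding: $\rho(y)$ with $|\rho(y)-y|\le\frac12$. If $t\in\mathbb Z$ and $|y-t|\le\frac12-2^{-k}$, then $|\rho(y)-t|\le2^{-T}$.*

*(d) Division: a quotient $a(y)$ with $|y-qa(y)|\le q$, and a remainder $r(y)\in[-\frac12,q-\frac12]$. If $t\in\mathbb Z$ and $|y-t|\le\frac38$, they are within $2^{-T}$ of $\lfloor t/q\rfloor$ and $t\bmod q$, respectively.*

*(e) Selection: $e_0(y),\dots,e_{q-1}(y)\in[-1,1]$. If $t\in\{0,\dots,q-1\}$ and $|y-t|\le\frac38$, then $e_t(y)$ is within $2^{-T}$ of $1$, and the other outputs are within $2^{-T}$ of $0$.*

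*(f) Angle: $\vartheta(y)\in[0,1]$ with $|\vartheta(y)-\pi^{-1}\arccos y|\le2^{-T}$.*

*The schemes (a)–(e) have load $O(k+\log T)$ and cost $O(k+\sqrt T)$, with an additional cost $O(q)$ in (e). The scheme (f) has cost and load $O(T)$.*

*Proof.* See Appendix A. ∎

### 3.2. Integer powers

We now seek integers that approximate $\beta,\beta^2,\dots,\beta^J$. Rounding each power separately would cost on the order of $J^2$ products. Instead, we construct a sparse monic integer polynomial with a dominant root near $\beta$ and use the power sums of its roots, as in Bernoulli's root-finding method.

For example, take $\beta=10.3$. Rounding $\beta$ gives $a_0=10$. Rounding $\beta(\beta-10)=3.09$ gives $a_1=3$, and rounding $\beta^2\cdot0.09\approx9.55$ gives $a_2=10$. With $U(z)=1-10z-3z^2-10z^4$ we obtain

$$
-zU'(z)/U(z)=10z+106z^2+1090z^3+11258z^4+\cdots,
$$

whereas the powers of $\beta$ are approximately $10.3$, $106.1$, $1092.7$ and $11255.1$.

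In general, $1+\log J$ coefficients are needed. Their lengths grow geometrically, as in Brent's splitting of an argument [6], so the total work is dominated by the last one.

**Theorem 3.2.** *Fix an integer $h\ge4$. Let $J\ge2$ be a power of two, let $T\ge J$, and put $\ell=(2h+5)J$. For all integers $0\le t<2^\ell$ and $1\le j\le J$ there are integers $w_j(t)$ with*

$$
\big|4^{-hj}w_j(t)-(1+2^{-\ell}t)^j\big|\le2^{-(h-3)j}. \tag{3.1}
$$

*Moreover, there is a scheme of cost and load $O(T)$ on $[-\frac12,2^\ell-\frac12]$ with outputs $\tilde w_1(y),\dots,\tilde w_J(y)$ of modulus at most $2^{O(J)}$, such that $|\tilde w_j(y)-w_j(t)|\le2^{-T}$ whenever $|y-t|\le\frac38$. The implied constants depend only on $h$.*

*Proof.* Write $J=2^S$, $\ell_s=(2h+5)2^s$ and $D=3\cdot4^h$. We first describe an *exact run* on an integer $t$. Set

$$
t_S=t,\qquad t_{s-1}=\lfloor t_s/2^{\ell_{s-1}}\rfloor,\qquad \beta_s=4^h(1+2^{-\ell_s}t_s).
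$$

For $s=0,\dots,S$, let

$$
y_s=\beta_s^{2^s}-\sum_{r<s}a_r\beta_s^{2^s-2^r},\qquad a_s=\text{the integer nearest to }y_s+\tau_s. \tag{3.2}
$$

The shifts $\tau_s\in[-\frac12,\frac12]$ do not depend on $t$ and are chosen successively, as follows. Since $t_s$ determines $t_0,\dots,t_{s-1}$, it also determines $y_s$. Hence $y_s$ takes at most $2^{\ell_s}$ values. We choose $\tau_s$ so that all values of $y_s+\tau_s$ have distance at least $2^{-\ell_s-2}$ from $\frac12+\mathbb Z$. This is possible because the excluded shifts have measure at most $\frac12$.

Finally, define

$$
U(z)=1-\sum_{s=0}^Sa_sz^{2^s},\qquad \sum_{j\ge1}w_jz^j=-\frac{zU'(z)}{U(z)}. \tag{3.3}
$$

The $w_j$ are integers, since $U$ has integer coefficients and $U(0)=1$.

The *polynomial run* on a real input $y$ starts from $t_S=\rho(y)$. It uses Lemma 3.1(d) for the quotients and takes $a_s=\rho(y_s+\tau_s)$. At index $s$, the range parameter is $k=\ell_s+3$ and the accuracy parameter is a large constant multiple $T'$ of $T$.

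We establish the following statements for both runs:

$$
|y_s|\le D^{2^s},\qquad |a_s|\le2D^{2^s},\qquad |\psi_s(\beta_r)|\le2\quad(s\le r\le S), \tag{3.4}
$$

$$
|w_j-\beta_S^j|\le2^{(h+3)j}\qquad(1\le j\le J), \tag{3.5}
$$

where $\psi_s(Y)=Y^{2^s}-\sum_{r\le s}a_rY^{2^s-2^r}$.

To prove (3.4), note that in both runs $-1\le t_S\le2^\ell$ and $|t_s-2^{\ell_{s-1}}t_{s-1}|\le2^{\ell_{s-1}}$. Therefore

$$
1\le\beta_s\le D,\qquad |\beta_r-\beta_s|\le2\cdot4^h2^{-\ell_s}\le D\,2^{-\ell_s}\quad(r\ge s).
$$

We use induction on $s$. We have $y_0=\beta_0$, and $y_s=\beta_s^{2^{s-1}}\psi_{s-1}(\beta_s)$ for $s\ge1$. This gives the first bound in (3.4). In particular, $y_s+\tau_s$ lies in the input range of $\rho$. Thus $|\psi_s(\beta_s)|=|y_s-a_s|\le1$, and the second bound follows. On $[0,D]$ we then have

$$
|\psi_s'|\le2^s(2s+3)D^{2^s-1}\le(8D)^{2^s}/D.
$$

Since $8D\le2^{2h+5}$, it follows that $|\psi_s(\beta_r)-\psi_s(\beta_s)|\le1$. This proves the third bound.

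To prove (3.5), put $\beta=\beta_S$ and write $U(z)=(1-\beta z)G(z)$, where $G=1+\sum_{j\ge1} g_jz^j$ is a formal power series. For $j\le J$ with $2^s\le j<2^{s+1}$, we have $g_j=\beta^{j-2^s}\psi_s(\beta)$. Hence

$$
|g_j|\le2D^{j/2}\le\gamma^j,\qquad\gamma:=2^{h+2}.
$$

By (3.3), $\beta^j-w_j$ is the coefficient of $z^j$ in $zG'/G$. Up to degree $J$, that series is majorized coefficientwise by

$$
\frac{\gamma z}{(1-\gamma z)^2}\Big(1-\frac{\gamma z}{1-\gamma z}\Big)^{-1}=\sum_{j\ge1}(2^j-1)\gamma^jz^j .
$$

This proves (3.5). Both (3.1) and the bound on the outputs follow.

Next we bound the cost and the load. The roundings and divisions contribute

$$
\sum_{s\le S}O\big(2^s+\sqrt{T'}\big)=O\big(J+\sqrt T\log J\big)=O(T)
$$

to each. To form $y_s$, compute the first $2^s$ powers of $\beta_s/D\in[0,1]$ in $s$ layers, multiply by the $a_r$, and take a linear combination. This has cost and load $O(2^s)$.

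For (3.3) we use Sieveking's method [22]. Starting from $V_0=1$, set

$$
V_{s+1}=V_s(2-UV_s)\bmod z^{2^{s+1}},
$$

with $U$ truncated to the same order. Then $V_S=1/U\bmod z^J$, and $w_1,\dots,w_J$ are coefficients of $-zU'V_S$. Two polynomials in $z$ of degree $O(2^s)$ can be multiplied by evaluation and interpolation at roots of unity. This takes $O(2^s)$ products in $O(1)$ layers, because the Fourier transforms are linear. By (3.4), the coefficients of $z^j$ in $U$ and $1/U$ have modulus at most $(2D)^j$ and $(4D)^j$, respectively. All operands in step $s$ are therefore bounded by $2^{O(2^s)}$. So (3.3) has cost and load $O(J)$.

It remains to compare the two runs when $|y-t|\le\frac38$. By Lemma 3.1, their values of $t_s$ differ by at most $2^{-T'}$. Suppose that the same holds for $a_0,\dots,a_{s-1}$. By Lemma 2.1, the values of $y_s$ differ by at most $2^{O(J)-T'}$, with an implied constant independent of $T'$. This is below $2^{-\ell_s-3}$ if $T'/T$ is large enough. By the choice of $\tau_s$ and Lemma 3.1(c), the values of $a_s$ then differ by at most $2^{-T'}$. A last application of Lemma 2.1 gives $|\tilde w_j(y)-w_j(t)|\le2^{O(J)-T'}\le2^{-T}$. ∎

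## 4. The optimal number of multiplications

### 4.1. The packed evaluation scheme

In the variable $\arccos x$, we divide the interval into about $d/b$ cells. On each cell, $p$ is described to $b$ bits by $O(b)$ coefficients of $O(b)$ bits each. A scalar with $O(P)$ bits can hold $P/b$ such coefficients, so $O(db/P)$ scalars hold all the data. We arrange these scalars in a roughly square table. The corresponding bilinear form costs one product per row, that is, $O(\sqrt{db/P})$ products. Reading one block of digits from its value costs $O(P)$ more.

**Theorem 4.1.** *Let $d\ge2$, $b\ge2$ and $P\ge b+\log d$ be integers. Let $p$ be a real polynomial of degree at most $d$ with $\|p\|\le1$. Then there is a scheme of cost*

$$
O\big(\sqrt{db/P}+P\big)
$$

*and load $O(P)$ on $[-1,1]$ whose output $q$ satisfies $\|p-q\|\le2^{4-b}$.*

*Proof.* We make no attempt to optimize constants. Let $h=41$, let $J$ be the power of two in $[14b,28b)$, and let $\ell$ be as in Theorem 3.2. Put

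$$
R=\lceil P/b\rceil,\qquad L=\big\lceil\sqrt{d/(Pb)}\,\big\rceil,\qquad K=R\cdot bL\cdot L,\qquad H=2^{\ell-1}K.
$$

Then $Kb\ge d$ and $\log H=O(P)$. By Bernstein's inequalities, the function $F(\theta)=p(\cos\pi\theta)$ satisfies $|F(\theta)|\le e^{\pi d|\operatorname{Im}\theta|}$ on $\mathbb C$ and $|F'|\le\pi d$ on $\mathbb R$.

The main part of the proof is the construction of a polynomial $\Psi$ such that, for $y\in[0,H+\frac12]$,

$$
|\Psi(y)|\le8, \tag{4.1a}
$$

$$
|\Psi(y)-F(t^*/H)|\le4\cdot2^{-b}\quad\text{if } t^*\in\mathbb Z \text{ and } |y-t^*|\le\tfrac38. \tag{4.1b}
$$

*Step 1: local integer data.* For $0\le\nu<K$, let $F_\nu(u)=F(2(\nu+u-1)/K)$. On the disc $|u-\frac32|\le1$ we have

$$
|u^{-b}F_\nu(u)|\le2^be^{2\pi b}\le2^{11b}.
$$

By Cauchy's estimate, the Taylor polynomial of degree $13b$ of this function at $\frac32$ has error at most $2^{-2b}$ on $[1,2]$. Multiplying it by $u^b$ and expanding in monomials gives real numbers $\gamma_{\nu j}$ with

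$$
\Big|F_\nu(u)-\sum_{j=b}^{14b}\gamma_{\nu j}u^j\Big|\le2^{-b}\quad(1\le u\le2),\qquad \sum_j|\gamma_{\nu j}|\le2^{11b}\sum_{i\le13b}(5/2)^i\le2^{37b}.
$$

Let $u=1+2^{-\ell}t$, where $t$ is an integer in $[0,2^\ell)$. For $j\ge b$, the right-hand side of (3.1) is at most $2^{-38b}$. Replacing each $u^j$ by $4^{-hj}w_j(t)$ therefore changes the sum by at most $2^{-b}$.

Let $W=1200b$, and let $z_{\nu j}$ be an integer nearest to $2^{W-4}4^{-hj}\gamma_{\nu j}$. Since $|w_j(t)|\le2^{84j}$, this rounding adds an error of at most $2^{4-W}2^{1176b}\le2^{-b}$. Thus the integers $Z_\nu(t)=\sum_jz_{\nu j}w_j(t)$ satisfy

$$
\big|2^{4-W}Z_\nu(t)-F_\nu(1+2^{-\ell}t)\big|\le3\cdot2^{-b},\qquad |2^{-W}Z_\nu(t)|\le\tfrac18, \tag{4.2}
$$

for all $\nu$ and $t$.

*Step 2: packing.* Identify $\nu=i+R(k+bLl)$ with the triple $(i,k,l)$, where $0\le i<R$, $0\le k<bL$ and $0\le l<L$. Define the integers

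$$
\Theta_{k,l,j}=\sum_{i=0}^{R-1}2^{Wi}z_{(i,k,l),j}. \tag{4.3}
$$

They have modulus at most $2^{O(P)}$, since $WR=O(P)$.

An integer $t^*$ as in (4.1b) lies in $[0,2^\ell K)$. Write $t^*=2^\ell\nu^*+t$, with $0\le t<2^\ell$ and $\nu^*=(i^*,k^*,l^*)$. Then $F(t^*/H)=F_{\nu^*}(1+2^{-\ell}t)$.

The scheme starts from $y$ and applies Lemma 3.1(d) four times, each time to the preceding quotient, with divisors $2^\ell$, $R$, $bL$ and $L$. In the situation of (4.1b), the four remainders approximate $t$, $i^*$, $k^*$ and $l^*$. To the first we apply Theorem 3.2, obtaining $\tilde w_j$. To the other three we apply Lemma 3.1(e), obtaining selectors $e_i$, $e'_k$ and $e''_l$. All these calls use an accuracy parameter $T$ that is a large constant multiple of $P$. We then compute

$$
Y=\Big(\sum_i2^{-W(i+1)}e_i\Big)\sum_ke'_k\Big(\sum_{l,j}\Theta_{k,l,j}\,(e''_l\tilde w_j)\Big). \tag{4.4}
$$

This takes at most $LJ+bL+1$ products in $O(1)$ layers. For every $y$ in range, $Y$ and all operands in (4.4) have modulus at most $2^{O(P)}$.

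*Step 3: extraction.* Define $\Psi=16(Y-\rho(Y))$, where $\rho$ has accuracy parameter $T$ and a range parameter $O(P)$ that covers all values of $Y$. Then (4.1a) follows from Lemma 3.1(c).

In the situation of (4.1b), each selector and each $\tilde w_j$ is within $2^{-T}$ of its intended integer value. Hence $Y$ is within $2^{O(P)-T}$ of

$$
Y^*=\sum_{i=0}^{R-1}2^{W(i-i^*-1)}Z_{(i,k^*,l^*)}(t).
$$

The implied constant does not depend on $T$, so we can arrange that $|Y-Y^*|\le2^{-b-7}$ and $T\ge b+7$.

The terms of $Y^*$ with $i>i^*$ add up to an integer. By (4.2), the term with $i=i^*$ has modulus at most $\frac18$, and the terms with $i<i^*$ have total modulus at most $2^{-W-2}$. Therefore $\rho(Y)$ is within $2^{-T}$ of that integer, and

$$
|\Psi(y)-2^{4-W}Z_{\nu^*}(t)|\le16\,\big(2^{-W-2}+2^{-b-7}+2^{-T}\big)\le2^{-b}.
$$

Together with (4.2), this proves (4.1b).

*Step 4: all inputs.* For $x\in[-1,1]$, let $\theta=\pi^{-1}\arccos x$ and $y=H\vartheta(x)\in[0,H]$, where $\vartheta$ has error at most $1/H$. Call a number *good* if it is within $\frac38$ of an integer. At least one of $y$ and $y+\frac12$ is good. If $t^*$ is the integer nearest to a good one, then $|t^*/H-\theta|\le2/H$. Hence

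$$
|F(t^*/H)-p(x)|\le2\pi d/H\le4\pi b\,2^{-\ell}\le2^{-b}.
$$

So $\Psi$ differs from $p(x)$ by at most $5\cdot2^{-b}$ at a good argument, and by at most $9$ at either argument.

Put $\chi=\frac12\big(1+\sigma(\operatorname{Re}\zeta(2y))\big)\in[0,1]$, where $\zeta$ has error at most $\frac14$, and $\sigma$ has range parameter $2$ and accuracy parameter $b$. If $y$ is not good, then $\cos2\pi y<-1/\sqrt2$, so $\chi\le2^{-b}$. Similarly, $1-\chi\le2^{-b}$ if $y+\frac12$ is not good. It follows that

$$
q=\chi\,\Psi(y)+(1-\chi)\,\Psi\big(y+\tfrac12\big)
$$

satisfies $\|p-q\|\le14\cdot2^{-b}$.

The scheme uses a bounded number of the building blocks of Section 3, and two copies of (4.4). Each has load $O(P)$ and cost $O(P+bL)$. Since $bL\le\sqrt{db/P}+b$, the proof is complete. ∎

Only the table (4.3) depends on $p$. It is obtained by rounding linear functions of the coefficients of $p$, so no nonlinear system has to be solved.

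### 4.2. Optimality

A triplet has only $O(m^2)$ entries, but the value $q(x)$ is a polynomial of degree nearly $2^{m+1}$ in those entries. The next lemma shows that, at accuracy $2^{-b}$, each entry carries at most $O(m+b)$ useful bits. Let $V_b$ be the set of $2^b$ equally spaced points in $[-1,1]$, including the endpoints.

**Lemma 4.2.** *Let $\phi_1,\dots,\phi_N$ be real polynomials in $s$ real variables, of degree at most $D$, where $D\ge1$. Suppose that for every $v\in V_b^N$,*

$$
\inf_{\xi\in\mathbb R^s}\max_k|\phi_k(\xi)-v_k|\le2^{-b}.
$$

*Then $Nb\le12s(b+\log D)$.*

*Proof.* We may assume that $x:=N/s\ge1$. Warren's theorem [23, Theorem 3] states that $N'\ge s$ real polynomials of degree at most $D$ in $s$ variables realize at most $(4eDN'/s)^s$ sign vectors in $\{-1,1\}^{N'}$. We apply it to the $N(2^b-1)$ polynomials $\phi_k-\mu$, where $\mu$ runs over the midpoints of neighboring points of $V_b$.

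Half the spacing of $V_b$ exceeds $2^{-b}$. Hence different vectors $v$ produce different sign vectors, and

$$
xb\le\log(4eD)+b+\log x.
$$

Since $\log x\le1+xb/2$, we obtain $xb\le2(\log(8e)+b+\log D)\le12(b+\log D)$. ∎

By induction, $Q_{k+2}$ in (2.1) has degree at most $2^{k+1}-2$ in the entries of $(A,B,c)$. For fixed points $x_k$ and $m\ge1$, the lemma therefore applies to $\phi_k=\operatorname{Re}q(x_k)$, regarded as polynomials in the real and imaginary parts of the entries, with

$$
s=2(m^2+4m+2)\le14m^2,\qquad D=2^{m+1}. \tag{4.5}
$$

**Theorem 4.3.** *There are absolute constants $c,C>0$ such that, for all integers $d\ge2$ and $b\ge1$,*

$$
c\min\{d^{1/2},(db)^{1/3}\}\le M(d,b)\le C\min\{d^{1/2},(db)^{1/3}\}.
$$

*Proof.* If $b\ge\sqrt d$, the upper bound follows from the Paterson–Stockmeyer method. Otherwise $b\le(db)^{1/3}$, and we apply Theorem 4.1 with $b+4$ in place of $b$ and

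$$
P=b+4+\lceil\log d\rceil+\lceil(db)^{1/3}\rceil\asymp(db)^{1/3}.
$$

For the lower bound, let $m=M(d,b)$. Then $m\ge1$, since $2x^2-1$ has distance one from the linear polynomials. Let $N=\lceil d/2\rceil$, and let $x_1,\dots,x_N$ be the zeros of the Chebyshev polynomial $T_N$. The Hermite–Fejér polynomials

$$
h_k(x)=(1-xx_k)\Big(\frac{T_N(x)}{N(x-x_k)}\Big)^2
$$

have degree at most $2N-1\le d$. They are nonnegative on $[-1,1]$, they sum to one, and $h_k(x_l)=\delta_{kl}$. Thus, for $v\in V_b^N$, the polynomial

$$
p_v=\sum_kv_kh_k \tag{4.6}
$$

satisfies $\|p_v\|\le1$ and $p_v(x_k)=v_k$. Lemma 4.2 and (4.5) give $Nb\le168m^2(m+1+b)$. This implies $db=O(m^3)$ if $b\le m$, and $d=O(m^2)$ otherwise. ∎

### 4.3. Finite precision

We call a triplet a *$P$-bit scheme for $p$ with error $2^{-b}$* if it has the following two properties.

- Its entries are integer multiples of $2^{-P}$ of modulus at most $2^P$.
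- Let $X$ be any Hermitian matrix with $\|X\|\le1$, and add an arbitrary matrix of norm at most $2^{-P}$ to each product in (2.1). Then all computed $Q_k$ have norm at most $2^P$, and the output is within $2^{-b}$ of $p(X)$.

For $n\times n$ matrices, floating-point arithmetic with $O(P+\log(mn))$ bits commits errors of this size. Let $M_P(d,b)$ be the least $m$ such that every real polynomial of degree at most $d$ with $\|p\|\le1$ has such a scheme with $m$ products.

**Theorem 4.4.** *There is an absolute constant $C_0$ such that, for integers $d\ge2$, $b\ge1$ and $C_0(b+\log d)\le P\le(db)^{1/3}$,*

$$
M_P(d,b)\asymp\sqrt{db/P}.
$$

*The lower bound holds for every $P\ge1$.*

*Proof.* The $2^{Nb}$ polynomials (4.6) have mutual distances greater than $2\cdot2^{-b}$, so they require different triplets. Hence

$$
(2\cdot4^P+1)^{m^2+4m+2}\ge2^{Nb}.
$$

Since $m\ge1$, this gives the lower bound.

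For the upper bound, apply Theorem 4.1 with $b+5$ in place of $b$ and $P'=\lfloor P/C_1\rfloor$ in place of $P$. The constant $C_1$ is chosen below, and $C_0$ is then taken so large that $P'\ge b+5+\log d$. The approximation error is at most $2^{-b-1}$. The cost is $m=O(\sqrt{db/P})$, because $P^3\le db$. The load is $\lambda=O(P')$, and also $\log m=O(P')$.

After the linear combinations are merged, the entries of the triplet have modulus at most $2^\lambda$. The exact factors in (2.1) have norm at most $2^\lambda$, and $\|Q_k\|\le4^\lambda$. Round the entries to multiples of $2^{-P}$. As long as the computed quantities are within one of their exact values, this changes each factor, and the output, by at most $(m+2)(4^\lambda+1)2^{-P}$.

The perturbed run of the rounded triplet is therefore a run of the original scheme with perturbations of norm $2^{O(P')-P}$. The induction in Lemma 2.1 shows that all errors remain bounded by $2^{O(P')-P}$. For large $C_1$ this is at most $2^{-b-1}$, and all entries and norms are at most $2^P$. ∎

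Within this range, doubling the working precision saves a factor of order $\sqrt2$ in the number of products. The cube-root cost is attained with $P\asymp(db)^{1/3}$, and with no smaller order of precision.

## 5. Function classes

### 5.1. Functions of finite smoothness

Let $E_d(f)$ be the error of best approximation of a real function $f\in C[-1,1]$ by polynomials of degree at most $d$. The Jackson inequality [7, Chapter 7] states that $E_d(f)\le C_r\omega_r(f,1/d)$ for $d\ge r$.

Applying Theorem 4.3 directly to a best approximation would lose a logarithmic factor. We avoid this by treating the components of high degree with low relative accuracy, a device also used in [21].

**Theorem 5.1.** *For every integer $r\ge1$ there is a constant $C_r$ such that*

$$
E_m^*(f)\le C_r\,\omega_r(f,m^{-3})
$$

*for all real $f\in C[-1,1]$ and all $m\ge r$. Moreover, for $0<\alpha\le r$ and $m\ge r$,*

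$$
\sup\{E_m^*(f):\ \omega_r(f,t)\le t^\alpha\text{ for all }t>0\}\asymp m^{-3\alpha},
$$

*with constants depending only on $r$.*

*Proof.* All constants in this proof may depend on $r$. Let $p_j$ be a best approximation to $f$ of degree at most $2^j$, and let $j_0=\lceil\log r\rceil$. For $k\ge j_0$,

$$
p_k=p_{j_0}+\sum_{j_0<j\le k}(p_j-p_{j-1}).
$$

Since $\omega_r(f,2t)\le2^r\omega_r(f,t)$, Jackson's inequality gives

$$
\|p_j-p_{j-1}\|\le2E_{2^{j-1}}(f)\le C\,2^{r(k-j)}\omega_r(f,2^{-k}).
$$

Evaluate $p_{j_0}$ exactly. Using Theorem 4.3, approximate $p_j-p_{j-1}$ with relative error $2^{-b_j}$, where $b_j=(r+1)(k-j)+1$. The errors form a geometric series, so the total error, including $\|f-p_k\|$, is $O(\omega_r(f,2^{-k}))$. The total cost is

$$
O(1)+\sum_{j\le k}O\big((2^jb_j)^{1/3}\big)=O(2^{k/3}).
$$

For large $m$ we can thus take $2^k\asymp m^3$. For the finitely many remaining values $m\ge r$, the claim follows from $E_m^*(f)\le E_r(f)$.

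For the lower bound, let $N=505m^3$ and $x_k=-1+(2k-1)/N$ for $1\le k\le N$. Fix a smooth function $\psi$ supported in $(-1,1)$ with $\psi(0)=1$. For $v\in\{-1,1\}^N$, let

$$
f_v(x)=\sum_kv_k\,\psi(N(x-x_k)).
$$

Then $\omega_r(f_v,t)\le C\min\{1,(Nt)^r\}\le C(Nt)^\alpha$. If $E_m^*(f_v)\le\frac12$ held for all $v$, then Lemma 4.2 with $b=1$ would give $N\le168m^2(m+2)\le504m^3$, a contradiction. Hence some function $f_v/(CN^\alpha)$ belongs to the class and has error at least $1/(2CN^\alpha)$. ∎

### 5.2. Analytic functions

Let $\mathcal A_\delta$ consist of the functions that are real on $[-1,1]$, and are analytic and bounded by one inside the ellipse with foci $\pm1$ and sum of semiaxes $e^\delta$. The following result shows that the standard approach has the optimal order when the ellipse is wide or the accuracy is very high, and not otherwise.

**Corollary 5.2.** *For $0<\delta\le1$ and integers $b\ge8$, the least $m$ such that $E_m^*(f)\le2^{-b}$ for all $f\in\mathcal A_\delta$ satisfies*

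$$
m\asymp\min\{(b/\delta)^{1/2},\,(b^2/\delta)^{1/3}\}.
$$

*Proof.* By Akhiezer's theorem [2], $E_d(f)\le\frac8\pi e^{-\delta(d+1)}$ for $f\in\mathcal A_\delta$. For $d=\lceil(b+3)/\delta\rceil$, the best approximation thus has error at most $2^{-b-1}$ and norm at most two. Hence $m\le M(d,b+2)$.

Conversely, let $d=\lfloor b/(4\delta)\rfloor\ge2$. A real polynomial of degree at most $d$ with $\|p\|\le1$ is bounded by $e^{\delta d}\le2^{\lceil b/2\rceil}$ in the ellipse. So $2^{-\lceil b/2\rceil}p\in\mathcal A_\delta$, and $m\ge M(d,\lfloor b/2\rfloor)$. Both bounds now follow from Theorem 4.3. ∎

### 5.3. Non-Hermitian matrices

Theorem 4.3 extends to a diagonalizable matrix with eigenvalues in $[-1,1]$: it suffices to increase $b$ by the logarithm of the condition number of an eigenvector matrix. If we require accuracy for all matrices with $\|X\|\le1$, the relevant norm is instead the maximum norm on the unit disc, by von Neumann's inequality. Let $M^{\mathbb D}(d,b)$ be the analogue of $M(d,b)$ for complex polynomials and that norm.

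On the disc, an approximation must nearly reproduce Taylor coefficients. These have low degree in the parameters, a fact used by Schnorr [20] for exact evaluation.

**Theorem 5.3.** *There are absolute constants $c,C>0$ such that, for $d\ge2$ and $b\ge3$,*

$$
c\Big(\frac{db}{b+\log d}\Big)^{1/2}\le M^{\mathbb D}(d,b)\le C\,d^{1/2}.
$$

*Proof.* The upper bound is that of [17]. For the lower bound, let $m=M^{\mathbb D}(d,b)$. Then $m\ge1$, as the example $z^2$ shows.

Every triplet is equivalent to one with $a_{k1}=b_{k1}=0$ for all $k$ [14, Section 3.2]. In this form, $Q_2,\dots,Q_{m+2}$ have no constant term. The coefficient of $z^j$ in each of them has degree at most $2j-2$ in the entries. This follows by induction, since a product of terms of orders $j_1,j_2\ge1$ has degree at most $(2j_1-1)+(2j_2-1)$. The coefficient of $z^j$ in the output $q$ therefore has degree at most $\max\{1,2j-1\}$.

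Let $N=\lceil d/2\rceil$ and $\omega=e^{2\pi i/N}$. Consider the normalized Fejér kernel

$$
\kappa(z)=\frac1N\sum_{|j|<N}\Big(1-\frac{|j|}N\Big)z^j.
$$

On the unit circle, the functions $\kappa(z\omega^{-k})$, $1\le k\le N$, are nonnegative and sum to one. For $v\in V_{b-2}^N$, the polynomial $p_v(z)=z^N\sum_kv_k\kappa(z\omega^{-k})$ thus has degree at most $d$ and is bounded by one on the disc. It satisfies $p_v(\omega^k)=v_k$.

Let $\mathcal V$ be the de la Vallée Poussin mean that reproduces polynomials of degree at most $2N$ and annihilates $z^j$ for $j\ge4N$. Its norm is at most three. If $q$ is within $4\cdot2^{-b}/3$ of $p_v$ on the disc, then $\phi_k=\operatorname{Re}(\mathcal Vq)(\omega^k)$ is within $2^{-(b-2)}$ of $v_k$. Each $\phi_k$ has degree at most $8N$ in the real parameters. Lemma 4.2 gives

$$
N(b-2)\le168m^2\big(b-2+\log(8N)\big),
$$

which proves the lower bound. ∎

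## 6. Conclusions

The set $\Pi^*_{2^m}$ has dimension $m^2$, but on an interval it approximates functions of finite smoothness as well as the polynomials of degree $m^3$ do. Theorem 4.3 locates the transition between these two regimes, and Theorem 4.4 gives the working precision needed at each point in between.

The results concern the number of products, and we do not claim that the scheme is competitive in double precision. Its constants are large. Moreover, Theorem 4.4 shows that the number of products multiplied by the word length grows like $\sqrt{dbP}$. A reduction in running time can therefore be expected only where additional precision is cheap compared with additional products.

Several questions remain open. We have not determined the best constant in (1.2). On the disc, a gap of at most a factor of order $\sqrt{\log d}$ remains when $b<\log d$. Finally, our lower bounds concern the worst function in a class, and they do not determine $E_m^*(f)$ for particular functions such as the exponential.

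## Appendix A. Auxiliary material for the proof of Lemma 3.1

The proof uses three classical tools.

*Paterson–Stockmeyer evaluation.* Consider a polynomial of degree $D\ge2$ whose coefficients have absolute sum $O(1)$. Put $r=\lceil\sqrt{D+1}\,\rceil$. The powers $y^j$ and $y^{rj}$, $j\le r$, can be formed in $O(\log D)$ layers, and three further layers give the polynomial. On $[-1,1]$ this has cost $O(\sqrt D)$ and load $O(\log D)$.

*Newton–Schulz iteration.* The map $z\mapsto z(3-z^2)/2$ preserves $[-1,1]$ and preserves signs there. Its iterates satisfy $1-z_{j+1}^2=(1-z_j^2)^2(1-z_j^2/4)$. Hence

$$
0\le1-|z_j|\le1-z_j^2\le\exp(-2^jz_0^2). \tag{A.1}
$$

Each step has cost and load $O(1)$.

*Recovery of an angle.* For $|\phi|\le\pi/2$,

$$
\phi=\sin\phi\sum_{j\ge0}g_j(1-\cos\phi)^j,\qquad g_j=\frac{2^j(j!)^2}{(2j+1)!}\le2^{-j},\qquad\sum_jg_j=\frac\pi2.
$$

Let $\Phi_D(c,s)=s\sum_{j\le D}g_j(1-c)^j$ for $(c,s)\in[0,1]\times[-1,1]$. Then $|\Phi_D|\le\pi/2$. If $c$ and $s$ are within $\eta$ of $\cos\phi$ and $\sin\phi$, then

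$$
|\Phi_D(c,s)-\phi|\le4\eta+2^{-D}, \tag{A.2}
$$

because $\sum_jjg_j\le2$.

### Proof of Lemma 3.1

(a) Approximate $e^{i\pi y/2^k}$ by its Taylor polynomial of degree $O(k+T)$ in $y/2^k$, with error at most $3^{-k}2^{-T-1}$. Square the result $k$ times. Each squaring at most triples the error, and the squared quantities have modulus at most two. Finally, divide by the constant $1+2^{-T-1}$.

(b) Apply $2k+\lceil\log T\rceil$ Newton–Schulz steps to $z_0=y$, and use (A.1).

(c) Compute $\zeta(y)=c+is$ with accuracy parameter $T+k+5$, and $\sigma=\sigma(c)$ with accuracy parameter $T+5$. Since $\sigma c\in[0,1]$, the polynomial

$$
\rho(y)=y-\pi^{-1}\Phi_T(\sigma c,\sigma s)
$$

satisfies $|\rho(y)-y|\le\frac12$.

Suppose that $y=t+f$ with $t\in\mathbb Z$ and $|f|\le\frac12-2^{-k}$. Then $\cos\pi f\ge2^{1-k}$, so $(-1)^tc\ge2^{-k}$. Consequently $|\sigma\zeta(y)-e^{i\pi f}|\le2^{-T-4}$, and (A.2) gives $|\rho(y)-t|\le2^{-T}$.

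(d) Use $\rho$ with parameters $k+3$ and $T+k+3$, and set

$$
y'=\rho(y),\qquad a=\rho\Big(\frac{y'+1/2}{q}-\frac12\Big),\qquad r=y'-qa.
$$

The bounds valid for all inputs follow because $\rho$ moves its argument by at most $\frac12$. If $|y-t|\le\frac38$, then $|y'-t|\le2^{-T-k-3}\le\frac14$. The argument of the second rounding is then within $\frac12-\frac1{4q}$ of $\lfloor t/q\rfloor$. So $a$ has error at most $2^{-T-k-3}$, and $r$ has error at most $(q+1)2^{-T-k-3}\le2^{-T}$.

(e) Compute $\xi=\zeta(2\rho(y)/q)$, using parameters $k+3$ and $T+k+4$ in both schemes. Form the powers $\xi^r$, $r<q$, in $O(\log(2q))$ layers, and put

$$
e_j=\operatorname{Re}\,\frac1q\sum_{r=0}^{q-1}\xi^re^{-2\pi ijr/q}.
$$

Since $|\xi|\le1$, we have $|e_j|\le1$. If $|y-t|\le\frac38$, then $|\xi-e^{2\pi it/q}|\le2^{-T-k-1}$. Each power thus has error at most $2^{-T}$, and the claim follows from the orthogonality relations for roots of unity.

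(f) For $v\in[0,1]$, set $r_0=u_0=v$ and

$$
r_{j+1}=r_j(3-u_j)/2,\qquad u_{j+1}=u_j(3-u_j)^2/4.
$$

Then $u_j=z_j^2$ and $r_j=z_j\sqrt v$, where $z_j$ are the Newton–Schulz iterates of $\sqrt v$. In particular, $r_j,u_j\in[0,1]$. By (A.1),

$$
0\le\sqrt v-r_j\le\sqrt v\,e^{-2^jv}\le2^{-j/2}.
$$

With $j=2T+6$, this gives approximations $c,s\in[0,1]$ of $\sqrt{(1+y)/2}$ and $\sqrt{(1-y)/2}$, with error at most $2^{-T-3}$. These square roots are the cosine and sine of $\frac12\arccos y$. By (A.2), the polynomial $\vartheta=\frac2\pi\Phi_{T+1}(c,s)$ has the required properties. Its cost and load are $O(T)$. ∎
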